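\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,enumerate}
\usepackage{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\prob}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{\mathbf{1}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\cl}{\mathcal{C}}
\newcommand{\qed}{\hfill $\square$}
\newcommand{\pf}[1]{\noindent\textit{Proof of #1:}}

\begin{document}
\title{Factorization Formulas for Percolation on\\ Arbitrary Triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study site percolation with parameter $1/2$, or with any parameters not smaller than $1/2$,
on an arbitrary planar triangulation and, more generally, on a simply connected simplicial complex of any dimension.
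Let $\tau(A)$ be the probability that a finite set $A$ lies in one open cluster.
We prove that $\tau(A\cup\{x\})/\tau(A)$ lies between $1/16$ and $512$ times the maximum of
$\sqrt{\tau(x,a)\tau(x,b)/\tau(a,b)}$ over distinct $a,b\in A$.
Thus every $n$-point connection probability factorizes into two-point functions, up to an absolute constant per point.
No symmetry of the graph, degree bound or box-crossing estimate is assumed.
We also prove an asymptotically exact factorization formula for weakly connected groups of points.
As consequences, the logarithm of the two-point function defines a Gromov hyperbolic distance,
and every point of its boundary has an incipient infinite cluster.
\end{abstract}

\begin{center}
{\small {\it 2020 Mathematics Subject Classification.} 60K35 (82B43).}
\end{center}

\section{Introduction and Main results.}
This paper is about the probability $\tau(x_1,\dots,x_n)$ that $n$ given sites belong to one open cluster in site percolation.
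We refer to \cite{G99} for background. A factorization formula expresses this probability through the two-point function.
The known exact formulas concern the ratio
\[
 R(a,b,c):=\frac{\tau(a,b,c)^2}{\tau(a,b)\,\tau(b,c)\,\tau(a,c)}
\]
for critical percolation on the triangular lattice, as the mesh tends to zero.
For two boundary points and one interior point of the half-plane, Simmons, Kleban and Ziff \cite{SKZ07} predicted
that $R$ tends to an explicit constant $K_F$. Conijn \cite{C15} proved this, building on the continuum result of
Beliaev and Izyurov \cite{BI12}. For three points in the plane, the limit predicted by Delfino and Viti \cite{DV11}
was established by Camia \cite{Cam24} and Ang, Cai, Sun and Wu \cite{ACSW}.

Conijn suggested factorization as a route to the correlation functions of higher order.
Exact results now reach four points \cite{Cai26,Boot26}. They rest on conformal invariance, which has to be
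established for each model; see \cite{S01} for the triangular lattice and \cite{Vor26} for the Poisson--Voronoi model.
We ask what remains true for \emph{every} number of points on \emph{every} triangulation.
The answer is that factorization always holds up to absolute constants, and that the reason is topological.

To state this, call a finite connected graph \emph{simply connected} if the edge set of each cycle is a sum, modulo $2$,
of edge sets of triangles. Call an infinite graph simply connected if it is the union of an increasing sequence of
finite simply connected subgraphs. Examples are all triangulations of the sphere, the disc, the half-plane and the plane,
and the graphs of finite simply connected simplicial complexes of any dimension.

Throughout the paper $G$ is a simply connected graph with vertex set $V$, and the vertices are open independently, with probabilities
\[
 p_v\in[1/2,1],\qquad v\in V.
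\]
The main case is $p_v\equiv 1/2$. For a finite nonempty $A\subset V$, let $\tau(A)$ be the probability that $A$ is contained in one
open cluster. In particular $\tau(x,x)=\tau(\{x\})=p_x$. We put
\[
 g_x(a,b):=\sqrt{\frac{\tau(x,a)\,\tau(x,b)}{\tau(a,b)}}.
\]
Our first main result gives the cost of adding one point to an arbitrary set.

\begin{thm}\label{thm:main}
 Let $A\subset V$ be finite with $|A|\ge2$, and let $x\notin A$. Then
 \begin{equation}\label{eq:main}
  \frac1{16}\max_{\substack{a,b\in A\\ a\ne b}} g_x(a,b)\ \le\ \frac{\tau(A\cup\{x\})}{\tau(A)}\ \le\ 512\max_{\substack{a,b\in A\\ a\ne b}} g_x(a,b).
 \end{equation}
 Consequently, for all $n\ge3$ and all distinct $x_1,\dots,x_n$,
 \begin{equation}\label{eq:npoint}
  16^{-(n-2)}\ \le\ \frac{\tau(x_1,\dots,x_n)}{\tau(x_1,x_2)\prod_{k=3}^n\max_{i<j<k} g_{x_k}(x_i,x_j)}\ \le\ 512^{\,n-2}.
 \end{equation}
 For three distinct points one has
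 \begin{equation}\label{eq:three}
  \frac1{16}\le R(a,b,c)\le 64 .
 \end{equation}
\end{thm}

The constants in \eqref{eq:main} depend neither on the graph nor on the size of $A$, and the points may lie anywhere, including on a boundary.
For a random triangulation, such as the Poisson--Delaunay or the uniform infinite planar triangulation,
the theorem applies to each realization.

On regular planar lattices, estimates of this kind go back to Kesten \cite{K86} and are proved by gluing paths with the
Russo--Seymour--Welsh (RSW) theory. That theory uses symmetries of the lattice \cite{KT23}.
For general triangulations, even drawn as square tilings, box-crossing is the subject of a conjecture of Benjamini \cite{B18}.
The closest result on general graphs is Gladkov's inequality \cite{Gl24}, which says that $R\le8$ for bond percolation.
There is no lower bound on $R$ in that generality. Hutchcroft \cite{H25} extended Gladkov's inequality to $n$ points, and
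obtained two-sided $n$-point estimates, for fixed $n$, for critical long-range percolation on $\mathbb{Z}^d$ in low effective dimension.
To our knowledge the lower bounds in Theorem \ref{thm:main}, and the uniformity of the upper bound in $|A|$, are new for general triangulations.

Our second main result is a factorization formula that becomes exact when two groups of points are weakly connected to each other.

\begin{thm}\label{thm:exact}
 Let $A,B\subset V$ be finite, nonempty and disjoint, and suppose that
 \[
  \theta:=\frac{\tau(A\cup B)}{\tau(A)\,\tau(B)}<\frac14 .
 \]
 Then, for all nonempty $A'\subset A$ and $B'\subset B$,
 \begin{equation}\label{eq:exact}
  (1-4\theta)^2\ \le\ \frac{\tau(A\cup B)\,\tau(A'\cup B')}{\tau(A\cup B')\,\tau(A'\cup B)}\ \le\ (1-4\theta)^{-2}.
 \end{equation}
\end{thm}

For instance $\tau(A\cup B)=(1+O(\theta))\,\tau(A\cup\{b\})\,\tau(\{a\}\cup B)/\tau(a,b)$ for $a\in A$ and $b\in B$.
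This is a counterpart of the ratio limit theorems in \cite{K86,GPS13,C15,Cam24}, with an explicit error that does not refer to any embedding of the graph.

We give three consequences. Put
\[
 d(x,y):=-\log\frac{\tau(x,y)}{\sqrt{p_xp_y}},\qquad (a|b)_x:=\tfrac12\bigl(d(x,a)+d(x,b)-d(a,b)\bigr).
\]
The Harris inequality, applied conditionally on the middle point being open, shows that $d$ is a pseudometric.

\begin{cor}\label{cor:hyp}
 The space $(V,d)$ is Gromov hyperbolic with an absolute constant: for all $x,a,b,c\in V$,
 \[
  (a|c)_x\ \ge\ \min\{(a|b)_x,(b|c)_x\}-7\log 2 .
 \]
\end{cor}

The threshold $1/2$ cannot be lowered here. On the triangular lattice with any $0<p<1/2$, the distance $d$ is asymptotic to a norm
on the plane (see \cite[Chapter 6]{G99}), so it is not hyperbolic with any constant.

\begin{cor}\label{cor:iic}
 Let $o\in V$, and let $x_1,x_2,\dots$ be distinct vertices that converge to a point of the Gromov boundary of $(V,d)$,
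 that is, $(x_k|x_l)_o\to\infty$ as $k,l\to\infty$. Then the law of the cluster of $o$, conditioned on $o\lra x_k$,
 converges weakly on $\{0,1\}^V$. The limit depends only on $o$ and the boundary point.
\end{cor}

The last consequence says that the exact value of $R$ does not depend on the graph near the three points.
For disjoint connected sets $S_1,\dots,S_m$, let $\hat\tau(S_1,\dots,S_m)$ be the probability that they lie in one cluster
after their own vertices have been declared open. Define $\hat R(S_1,S_2,S_3)$ from $\hat\tau$ as $R$ was defined from $\tau$.

\begin{cor}\label{cor:univ}
 For $i=1,2,3$ let $x_i\in S_i\subset\Lambda_i$, where the sets $\Lambda_i$ are finite and disjoint, and $S_i$ and $V\setminus\Lambda_i$ are connected.
 Suppose that, for each $i$, the probability that some path from $S_i$ to $V\setminus\Lambda_i$ has only closed intermediate vertices
 is at most $\varepsilon<1$. Then
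 \[
  (1-\varepsilon)^{12}\le \frac{R(x_1,x_2,x_3)}{\hat R(S_1,S_2,S_3)}\le(1-\varepsilon)^{-12}.
 \]
\end{cor}

Hence the constants of \cite{SKZ07} and \cite{DV11} carry over to any sequence of triangulations for which
the connection probabilities of small discs, and the crossing probabilities of annuli, have the same limits as on the triangular lattice.

\medskip
\noindent\textbf{Remark: }We do not compute exact scaling limits of $n$-point functions, and we do not prove conformal invariance
or Benjamini's conjecture. Some slack in Theorem \ref{thm:main} is unavoidable: at $p=1/2$ one has $R=1$ for the vertices of a triangle
and $R=2$ for the leaves of a star with three edges. We have not tried to optimize the constants.

\bigskip
Section \ref{sec:prelim} contains the notation and two elementary lemmas.
Section \ref{subsec:explore} constructs an exploration that produces nested connected separating sets, each open with probability at least $1/2$.
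These take the place of RSW circuits. Section \ref{subsec:ratio} gives a method for bounding ratios of probabilities by an exploration.
The theorems and corollaries are proved in Sections \ref{subsec:pfmain}--\ref{subsec:pfcor}.


\section{Notation and Preliminaries.}\label{sec:prelim}
Along an exhaustion of an infinite graph, each $\tau(A)$ increases to its value in the whole graph.
It therefore suffices to prove Theorems \ref{thm:main} and \ref{thm:exact} and Corollary \ref{cor:hyp} for finite graphs.
We assume that $G$ is finite, except in the proofs of Corollaries \ref{cor:iic} and \ref{cor:univ}.

A set of vertices is \emph{connected} if it induces a connected subgraph. For $U\subset V$ we write $\partial U$ for the set of
vertices outside $U$ that have a neighbour in $U$. A \emph{region} is a set $U$ such that $U$ and $V\setminus U$ are both nonempty and connected.
The configuration is $\omega\in\{0,1\}^V$, with $\omega_v=1$ if $v$ is open. The open cluster of $x$ is $\cl(x)$; it is empty if $x$ is closed.
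The only correlation inequality that we quote is that of Harris \cite{Ha60}:
$\prob(E\cap F)\ge\prob(E)\prob(F)$ for increasing events $E$ and $F$.

Simple connectivity enters only through the following lemma. Its proof is the parity argument of Tim\'ar \cite{T13}.

\begin{lem}\label{lem:bdry}
 Let $U$ be a region and let $\partial U$ be partitioned into two nonempty sets $S_1,S_2$.
 Then some triangle has one vertex in each of $U$, $S_1$ and $S_2$. In particular $\partial U$ is connected.
\end{lem}

\pf{Lemma \ref{lem:bdry}}
Suppose there is no such triangle, and let $F$ be the set of edges between $U$ and $S_1$.
If a triangle contains an edge of $F$, its third vertex is in $U\cup\partial U$, hence in $U\cup S_1$.
The triangle then has exactly two edges in $F$. So every triangle, and therefore every cycle, has an even number of edges in $F$.
Now choose edges $u_1s_1$ and $u_2s_2$ with $u_i\in U$ and $s_i\in S_i$. Join $u_1$ to $u_2$ by a path in $U$,
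and $s_1$ to $s_2$ by a path in $V\setminus U$. The resulting cycle has exactly one edge in $F$, a contradiction.
\qed

\begin{defi}\label{defi:split}
 A set $S\subset V$ \emph{splits} a nonempty set $A\subset V$ if every connected set containing $A$ meets $S$.
 Equivalently, $A$ is not contained in a single component of $V\setminus S$. We put
 \[
  D_x(A):=\{\cl(x)\textrm{ splits }A\},\qquad D_x(a,b):=D_x(\{a,b\}).
 \]
\end{defi}

A set that meets $A$ splits $A$, and the empty set splits nothing. The event $D_x(A)$ is increasing, and it grows with $A$.

\begin{lem}\label{lem:split}
 \begin{enumerate}[(i)]
  \item $\tau(A\cup\{x\})\ge\tau(A)\,\prob(D_x(A))$.
  \item If $a,b,c$ are distinct, then $\tau(a,b)\ge\prob(D_a(b,c))\,\prob(D_b(a,c))$.
  \item If $|A|\ge2$ and $a\in A$, then $D_x(A)=\bigcup_{b\in A\setminus\{a\}}D_x(a,b)$.
 \end{enumerate}
\end{lem}

\pf{Lemma \ref{lem:split}}
(i) If $A$ lies in one open cluster and $D_x(A)$ occurs, then that cluster meets $\cl(x)$, and so it contains $x$. Apply the Harris inequality.

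(ii) By the Harris inequality it suffices to show that the two events together imply $a\lra b$.
On these events $a$ and $b$ are open. Suppose that their clusters are disjoint. Take a path from $c$ to $a$ and stop it at its first visit to
$\cl(a)\cup\cl(b)$. If it stops in $\cl(a)$, its union with $\cl(a)$ is connected, contains $a$ and $c$, and avoids $\cl(b)$.
This contradicts $D_b(a,c)$. If it stops in $\cl(b)$, it contradicts $D_a(b,c)$ in the same way.

(iii) The set $A$ lies in one component of $V\setminus\cl(x)$ if and only if each of the pairs $\{a,b\}$ does.
\qed

\medskip
The proof of Theorem \ref{thm:main} consists of reversing the inequalities (i) and (ii) up to absolute constants,
and showing that the union in (iii) is not much more likely than its most likely term.


\section{Proofs of the main results.}

\subsection{An exploration with two labels.}\label{subsec:explore}
We realize the configuration by independent spins $\sigma_v\in\{-1,0,1\}$ with
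\[
 \prob(\sigma_v=1)=\prob(\sigma_v=-1)=1-p_v,\qquad \prob(\sigma_v=0)=2p_v-1,
\]
and declare $v$ open if $\sigma_v\neq-1$. This is where $p_v\ge1/2$ is used.
Negating the spins in any fixed set preserves their law. Our use of this symmetry is a form of the colour switching
argument of planar percolation \cite{ADA99,S01}.

\begin{defi}\label{defi:round}
 A \emph{round} in a region $U$ is the following procedure.
 At the start no vertex of $U$ is revealed or labelled, and every vertex of $V\setminus U$ carries both labels $\oplus$ and $\ominus$.
 An unrevealed vertex of $U$ is \emph{eligible} if it has a neighbour with label $\oplus$ and a neighbour, possibly the same one, with label $\ominus$.
 As long as there are eligible vertices, reveal the spin of the first one, $v$, in a fixed order.
 Give $v$ the label $\oplus$ if $\sigma_v\ne-1$, and the label $\ominus$ if $\sigma_v\ne1$.
 The components of the set of vertices of $U$ that are never revealed are the \emph{cells} of the round.
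\end{defi}

Every revealed vertex has at least one label, and it has the label $\oplus$ exactly when it is open.
Every vertex of $U$ with a neighbour outside $U$ is revealed.

\begin{lem}\label{lem:round}
 A round in a region $U$ has the following properties.
 \begin{enumerate}[(i)]
  \item Every open revealed vertex is joined, by a path of open revealed vertices, to a vertex with a neighbour in $\partial U$.
  \item The spins $\sigma$ and $-\sigma$ give the same revealed vertices and the same cells.
  \item For $W\subset U$, the event that $W$ is a cell depends only on the spins in $U\setminus W$.
  \item Every cell $W$ is a region, and $\partial W$ consists of revealed vertices of $U$.
  For at least one of $\sigma$ and $-\sigma$, all vertices of $\partial W$ are open.
 \end{enumerate}
\end{lem}

\pf{Lemma \ref{lem:round}}
When a vertex is revealed, it has a neighbour that is in $\partial U$ or is an open vertex revealed earlier. This gives (i) by induction.
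Negating the spins exchanges the two labels and does not affect eligibility, which gives (ii).
If $W$ is a cell, the procedure has not read any spin in $W$, so changing these spins does not change its course. This gives (iii).

For (iv), the revealed vertices together with $V\setminus U$ form a connected set, and every cell is adjacent to this set.
So $V\setminus W$ is connected. No vertex of $W$ has a neighbour outside $U$, so $\partial W$ consists of revealed vertices.
Suppose that $\partial W$ contained both open and closed vertices. By Lemma \ref{lem:bdry}, a vertex of $W$ would be adjacent to one of each kind,
and it would be eligible. Hence $\partial W$ is entirely open or entirely closed. In the second case it is entirely open for $-\sigma$.
\qed

\medskip
We now iterate. Let $c\ne x$ be two vertices. The \emph{chain from $c$ to $x$} is the strictly decreasing sequence
\[
 U_0\supset U_1\supset\dots\supset U_N=\emptyset
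\]
defined as follows. The set $U_0$ is the component of $x$ in $V\setminus\{c\}$; it is a region with $\partial U_0=\{c\}$.
Given $U_j\neq\emptyset$, perform a new round in $U_j$. Let $U_{j+1}$ be the cell containing $x$, or the empty set if $x$ is revealed. Put
\[
 \Gamma_j:=\partial U_j\quad(j<N),\qquad \Gamma_N:=\{x\},\qquad O_j:=\{\textrm{all vertices of }\Gamma_j\textrm{ are open}\}.
\]
We regard $\sigma_c$ as revealed at the start. So, once $U_j$ has been found, the spins in $\Gamma_0,\dots,\Gamma_j$ have been read,
and no spin in $U_j$ has been read.

\begin{prop}\label{prop:chain}
 \begin{enumerate}[(i)]
  \item Each $\Gamma_j$ is connected. On $O_{j-1}\cap O_j$, the sets $\Gamma_{j-1}$ and $\Gamma_j$ lie in the same open cluster.
  \item Condition on any possible value of $(U_0,\dots,U_j)$. Then the events $O_0,\dots,O_j$ and the spins in $U_j$ are independent,
  each $O_i$ has probability at least $1/2$, and the spins in $U_j$ have their original law.
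 \end{enumerate}
\end{prop}

\pf{Proposition \ref{prop:chain}}
The sets $\Gamma_j$ are connected by Lemma \ref{lem:bdry}. The vertices of $\Gamma_j$ are revealed in the round in $U_{j-1}$,
so the rest of (i) follows from Lemma \ref{lem:round}(i).

For (ii), let the given value be $(W_0,\dots,W_j)$. The set $W_0$ is deterministic.
The conditioning event is $H_1\cap\dots\cap H_j$, where $H_i$ is the event that the round in $W_{i-1}$ leads to $W_i$.
By Lemma \ref{lem:round}, the event $H_i$ depends only on the spins in the block $W_{i-1}\setminus W_i$, and it is invariant under negating them.
These blocks are disjoint from each other, from $\{c\}$ and from $W_j$, and the $i$-th block contains $\Gamma_i$.
This proves the independence and the statement about $U_j$.
On $H_i$, the set $\Gamma_i$ is open for $\sigma$ or for $-\sigma$. This is Lemma \ref{lem:round}(iv) if $W_i\ne\emptyset$, and it is clear if $\Gamma_i=\{x\}$.
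By symmetry, $\Gamma_i$ is open with conditional probability at least $1/2$. Finally $\prob(O_0)=p_c\ge1/2$.
\qed

\medskip
For a region $U$ containing $x$, we say that $x$ \emph{has an arm in $U$} if an open path inside $U$ joins $x$ to a vertex with a neighbour outside $U$.
Let $\pi_x(U)>0$ be the probability of this event, and put $\pi_x(\emptyset):=1$.
Thus $\pi_x$ is a deterministic function of a set, and $\pi_x(U_j)$ is a random variable that is nondecreasing in $j$.

Let $A$ be a set with $c\in A$ and $x\notin A$. For the chain from $c$ to $x$ define
\[
 J(A):=\min\{j: U_j\cap A=\emptyset\}.
\]

\begin{lem}\label{lem:arm}
 $\EE\bigl[\pi_x(U_{J(A)})\bigr]\le4\,\prob(D_x(A))$.
\end{lem}

\pf{Lemma \ref{lem:arm}}
Write $J=J(A)$ and condition on $(U_0,\dots,U_J)$. Consider the event that $O_J$ occurs, that $O_{J-1}$ occurs if $J\ge1$,
and that $x$ has an arm in $U_J$ if $U_J\ne\emptyset$. By Proposition \ref{prop:chain}(ii), its conditional probability is at least $\pi_x(U_J)/4$.
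It remains to check that it implies $D_x(A)$.

On this event $\cl(x)$ contains $\Gamma_J$. If $J=0$, this says that $c\in\cl(x)$, so $\cl(x)$ splits $A$.
If $J\ge1$, then $\cl(x)$ also contains $\Gamma_{J-1}=\partial U_{J-1}$, by Proposition \ref{prop:chain}(i).
The set $U_{J-1}$ contains a point of $A$ and does not contain $c$. So every connected set containing $A$ meets $\partial U_{J-1}$.
\qed


\subsection{Ratios of probabilities.}\label{subsec:ratio}
An \emph{exploration} reveals spins one at a time, and never the same spin twice.
The choice of the next vertex, and the decision to stop, depend only on the spins seen so far.
Its \emph{record} is the pair $(S,\sigma_S)$, where $S$ is the set of revealed vertices.
For $\xi\in\{0,1\}^S$, let $\prob^{\xi}$ be the law of the configuration when the states in $S$ are set equal to $\xi$
and the other states keep their original law.

The next proposition is a form of the monotone coupling of a measure with its conditioned version, used for instance in \cite{Cam24}.
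Its advantage is that the exploration runs under the unconditioned measure, however unlikely the events are.

\begin{prop}\label{prop:ratio}
 Let $E,F\subset\{0,1\}^V$ be events, with $E$ increasing. Let $\varphi\ge0$ be a function of the final record of an exploration.
 Suppose that, for every possible final record $(S,\sigma_S)$,
 \begin{equation}\label{eq:hyp}
  \prob^{\xi}(F)\ge\varphi\,\prob^{\xi}(E)\qquad\textrm{for all }\xi\in\{0,1\}^S\textrm{ with }\xi\ge\omega_S .
 \end{equation}
 Then $\prob(F)\ge\EE[\varphi]\,\prob(E)$.
\end{prop}

\pf{Proposition \ref{prop:ratio}}
For a record at any stage, let $\Phi$ be the conditional expectation of $\varphi$ given that record.
We show by backward induction that \eqref{eq:hyp} holds at every stage with $\Phi$ in place of $\varphi$. For the empty record this is the proposition.

Take a record $(S,\sigma_S)$ after which the vertex $v$ is revealed, and let $\xi\ge\omega_S$. Write $p=p_v$.
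If $p=1$ the induction step is immediate, so let $p<1$.
Let $\Phi_1$ and $\Phi_0$ be the conditional expectations of $\varphi$ given in addition that $v$ is open, respectively closed.
Then $\Phi=p\Phi_1+(1-p)\Phi_0$. Let $e_i$ and $f_i$ be the probabilities of $E$ and $F$ when $\xi$ is extended by the value $i$ at $v$.
The extension by $1$ dominates the revealed states whatever $\sigma_v$ is. So the induction hypothesis gives
\[
 f_1\ge\Psi e_1,\qquad f_0\ge\Phi_0e_0,\qquad\textrm{where }\Psi:=\max\{\Phi_0,\Phi_1\}.
\]
Since $E$ is increasing, $e_1\ge e_0$. Therefore
\begin{align*}
 \prob^\xi(F)&\ge p\Psi e_1+(1-p)\Phi_0e_0\\
 &=\bigl(p\Psi+(1-p)\Phi_0\bigr)\,\prob^\xi(E)+p(1-p)(\Psi-\Phi_0)(e_1-e_0)\ \ge\ \Phi\,\prob^\xi(E).
\end{align*}
This completes the induction.\qed

\medskip
Applying the proposition in both directions gives a two-sided estimate.

\begin{lem}\label{lem:pinch}
 Let $E,F$ be increasing events of positive probability, and let $\varepsilon<1$. Call some final records of an exploration successful,
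 and suppose that success has probability at least $1-\varepsilon$.
 Suppose that for each successful record there is a number $\rho>0$ such that $\prob^\xi(F)=\rho\,\prob^\xi(E)$ for all $\xi\ge\omega_S$.
 Then, with $\lambda:=\EE[\rho\,;\textrm{success}]$,
 \[
  \lambda\le\frac{\prob(F)}{\prob(E)}\le\frac{\lambda}{(1-\varepsilon)^2}.
 \]
\end{lem}

\pf{Lemma \ref{lem:pinch}}
Proposition \ref{prop:ratio}, with $\varphi=\rho$ on success and $\varphi=0$ otherwise, gives the lower bound.
With $E$ and $F$ exchanged it gives $\prob(E)/\prob(F)\ge\EE[\rho^{-1};\textrm{success}]$.
By the Cauchy--Schwarz inequality, $\lambda\,\EE[\rho^{-1};\textrm{success}]\ge(1-\varepsilon)^2$.
\qed


\subsection{Proof of Theorem \ref{thm:main}.}\label{subsec:pfmain}
We treat the three parts of Lemma \ref{lem:split} in turn.

\begin{lem}\label{lem:one}
 If $A$ is nonempty and $x\notin A$, then
 \[
  \prob(D_x(A))\le\frac{\tau(A\cup\{x\})}{\tau(A)}\le8\,\prob(D_x(A)).
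 \]
\end{lem}

\pf{Lemma \ref{lem:one}}
The lower bound is Lemma \ref{lem:split}(i). For the upper bound, explore the chain from a point $c\in A$ to $x$ until $U_J$ has been found, where $J=J(A)$.
Let $E$ and $F$ be the events that $A\cup\{x\}$, respectively $A$, lies in one open cluster. We check \eqref{eq:hyp} for
\[
 \varphi:=\II_{O_J}/\pi_x(U_J).
\]
If $O_J$ fails or $U_J=\emptyset$, then $\varphi\le1$, and \eqref{eq:hyp} follows from $E\subset F$.
Otherwise $\partial U_J$ is connected and open in every $\xi\ge\omega_S$, and $S$ is disjoint from $U_J$.
An open path between points of $A$ that enters $U_J$ can then be rerouted through $\partial U_J$.
So under $\prob^\xi$ the event $F$ is determined by the states outside $U_J$.
The event $E$ requires $F$ and an arm of $x$ in $U_J$. Hence $\prob^\xi(E)\le\pi_x(U_J)\prob^\xi(F)$, which is \eqref{eq:hyp}.

We now use, in this order, Proposition \ref{prop:ratio}, Proposition \ref{prop:chain}(ii), Jensen's inequality and Lemma \ref{lem:arm}:
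\[
 \frac{\tau(A)}{\tau(A\cup\{x\})}\ \ge\ \EE[\varphi]\ \ge\ \frac12\,\EE\Bigl[\frac1{\pi_x(U_J)}\Bigr]\ \ge\ \frac1{2\,\EE[\pi_x(U_J)]}\ \ge\ \frac1{8\,\prob(D_x(A))}.
\]
This is the upper bound.\qed

\begin{lem}\label{lem:two}
 Let $a,b,c$ be distinct, and write $q_a=\prob(D_a(b,c))$, $q_b=\prob(D_b(a,c))$ and $q_c=\prob(D_c(a,b))$. Then
 \begin{equation}\label{eq:two}
  q_aq_b\le\tau(a,b)\le16\,q_aq_b,
 \end{equation}
 and
 \begin{equation}\label{eq:gq}
  \tfrac1{16}\,g_c(a,b)\le q_c\le4\,g_c(a,b).
 \end{equation}
\end{lem}

\pf{Lemma \ref{lem:two}}
The lower bound in \eqref{eq:two} is Lemma \ref{lem:split}(ii).
For the upper bound, construct the chain from $c$ to $a$ and the chain from $c$ to $b$ with the same spins.
A round does not depend on the target of the chain. So the two chains coincide as long as their current region contains both $a$ and $b$,
and the first chain loses $b$ at the same index as the second chain loses $a$. Let $U^a$ and $U^b$ be their sets at that index.
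Either one of them is empty, or they are different components of $V\setminus\{c\}$, or they are different cells of the same round.
In every case they are disjoint, and $b\notin U^a$, $a\notin U^b$.

Fix any possible value of $(U^a,U^b)$ and consider an independent configuration.
If $a\lra b$ in that configuration, then $a$ has an arm in $U^a$ and $b$ has an arm in $U^b$, with no requirement for an empty set.
These two events are independent. Hence
\[
 \tau(a,b)\le\pi_a(U^a)\,\pi_b(U^b)\qquad\textrm{almost surely.}
\]
Take square roots and expectations. The Cauchy--Schwarz inequality and Lemma \ref{lem:arm} give
\[
 \tau(a,b)\le\EE[\pi_a(U^a)]\;\EE[\pi_b(U^b)]\le16\,q_aq_b .
\]
This proves \eqref{eq:two}. Applying \eqref{eq:two} to all three pairs gives $q_c^2/16\le g_c(a,b)^2\le256\,q_c^2$, which is \eqref{eq:gq}.
\qed

\medskip
A union bound in Lemma \ref{lem:split}(iii) would lose a factor $|A|-1$. The next lemma avoids this loss.

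\begin{lem}\label{lem:three}
 If $|A|\ge2$, $a\in A$ and $x\notin A$, then
 \[
  \prob(D_x(A))\le16\max_{b\in A\setminus\{a\}}\prob(D_x(a,b)).
 \]
\end{lem}

\pf{Lemma \ref{lem:three}}
Let $t>0$ denote the maximum. We may assume that $t<1/16$. Order the set $A\setminus\{a\}$, and let $w_b$ be the probability that
$b$ is its first element for which $D_x(a,b)$ occurs. By Lemma \ref{lem:split}(iii), $\sum_bw_b=\prob(D_x(A))$.

Let $U$ be a region with $x\in U$ and $a\notin U$. If $b\notin U$ and $D_x(a,b)$ occurs, then $\cl(x)$ meets the connected set $V\setminus U$,
so $x$ has an arm in $U$. The events defining the numbers $w_b$ are disjoint, and therefore
\begin{equation}\label{eq:weights}
 \sum_{b\in A\setminus\{a\}}w_b\,\II\{b\notin U\}\le\pi_x(U).
\end{equation}

Consider the chain from $a$ to $x$, and let $K$ be the first index with $\pi_x(U_K)>8t$. It exists because $\pi_x(\emptyset)=1$.
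Let $b\in A\setminus\{a\}$ and $J_b=J(\{a,b\})$. By Lemma \ref{lem:arm} and Markov's inequality,
$\pi_x(U_{J_b})\le8t$ with probability at least $1/2$. On this event $J_b\le K-1$, since $\pi_x(U_j)$ is nondecreasing. Thus
\[
 \prob(K\ge1,\ b\notin U_{K-1})\ge\tfrac12\qquad\textrm{for every }b\in A\setminus\{a\}.
\]
On $\{K\ge1\}$ apply \eqref{eq:weights} to $U=U_{K-1}$, for which the right hand side is at most $8t$.
Taking expectations gives $\frac12\sum_bw_b\le8t$.
\qed

\medskip
We can now prove the theorem. For distinct $a,b\in A$ we have $D_x(a,b)\subset D_x(A)$.
So Lemma \ref{lem:one} and \eqref{eq:gq} give
\[
 \frac{\tau(A\cup\{x\})}{\tau(A)}\ge\prob(D_x(a,b))\ge\frac1{16}\,g_x(a,b).
\]
In the other direction, Lemma \ref{lem:one}, Lemma \ref{lem:three} and \eqref{eq:gq} give, for any $a\in A$,
\[
 \frac{\tau(A\cup\{x\})}{\tau(A)}\le8\,\prob(D_x(A))\le 8\cdot16\cdot4\max_{b\in A\setminus\{a\}}g_x(a,b).
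\]
This proves \eqref{eq:main}, and \eqref{eq:npoint} follows by adding the points one at a time. Finally,
\[
 R(a,b,c)=\frac{\tau(a,b,c)}{\tau(b,c)}\cdot\frac{\tau(a,b,c)}{\tau(a,b)}\cdot\frac1{\tau(a,c)}.
\]
By Lemma \ref{lem:one}, the product of the first two factors lies in $[q_aq_c,\,64\,q_aq_c]$.
By \eqref{eq:two}, $\tau(a,c)$ lies in $[q_aq_c,\,16\,q_aq_c]$. This gives \eqref{eq:three}.\qed


\subsection{Proof of Theorem \ref{thm:exact}.}\label{subsec:pfexact}
Choose $a\in A$ and $b\in B$, and consider the chain from $b$ to $a$. Put
\[
 I:=\min\{j:U_j\cap B=\emptyset\},\qquad K:=\min\{j:A\not\subset U_j\},\qquad L:=\max\{K-I,0\}.
\]
The indices $j$ with $I\le j<K$ are exactly those for which $A\subset U_j$ and $B\cap U_j=\emptyset$.
Explore the chain, and stop with success at the first such index for which $O_j$ occurs.
If there is none, stop at $K$ with failure.

We first show that
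\begin{equation}\label{eq:fail}
 \prob(\textrm{failure})\le4\theta .
\end{equation}
By Proposition \ref{prop:chain}(ii), conditionally on the whole chain $(U_0,\dots,U_N)$, failure has probability at most $2^{-L}$.
Let $D$ be the increasing event that some open cluster splits both $A$ and $B$.

The set $\Gamma_K$ splits $A$. Indeed, either $\Gamma_K=\{a\}$, or $\Gamma_K=\partial U_K$ where $U_K$ contains $a$ but not all of $A$.
For $j<I$ the set $\Gamma_j$ splits $B$, because $U_j$ contains a point of $B$ but not $b$. Also $\Gamma_0=\{b\}$ splits $B$.
Hence, if $K<I$, the event $O_K$ implies $D$. If $K\ge I$, then by Proposition \ref{prop:chain}(i) the events $O_j$ with
$\max\{I-1,0\}\le j\le K$ together imply $D$, and there are at most $L+2$ of them.
In both cases $D$ has conditional probability at least $2^{-L-2}$ given the chain. Therefore
\[
 \prob(\textrm{failure})\le\EE[2^{-L}]\le4\,\prob(D).
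\]
If each of $A$ and $B$ lies in an open cluster and $D$ occurs, then these two clusters coincide.
So $\tau(A\cup B)\ge\tau(A)\tau(B)\prob(D)$ by the Harris inequality, that is, $\prob(D)\le\theta$. This proves \eqref{eq:fail}.

On success let $U$ be the region at which the exploration stops.
It is unrevealed, it contains $A$, it avoids $B$, and its boundary is revealed, open and connected.
For nonempty $X\subset A$, let $\pi_X(U)>0$ be the probability that every point of $X$ has an arm in $U$. Let $Y\subset B$ be nonempty.
In a configuration in which $\partial U$ is open, $X\cup Y$ lies in one open cluster if and only if
\begin{enumerate}[(a)]
 \item every point of $X$ has an arm in $U$, and
 \item every point of $Y$ is joined to $\partial U$ by an open path outside $U$.
\end{enumerate}
The first condition depends only on the states in $U$, and the second only on the states outside $U$.
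So Lemma \ref{lem:pinch} applies to the events $F$ and $E$ that $A\cup Y$, respectively $A'\cup Y$, lies in one open cluster,
with $\rho=\pi_A(U)/\pi_{A'}(U)$ and $\varepsilon=4\theta$. It gives
\[
 \lambda\le\frac{\tau(A\cup Y)}{\tau(A'\cup Y)}\le\frac{\lambda}{(1-4\theta)^2},
\]
where $\lambda$ does not depend on $Y$. Dividing the case $Y=B$ by the case $Y=B'$ gives \eqref{eq:exact}.\qed


\subsection{Proofs of the corollaries.}\label{subsec:pfcor}

\pf{Corollary \ref{cor:hyp}}
If two of the four points coincide, the inequality holds in every pseudometric space. Let them be distinct.
By Lemma \ref{lem:split}(iii), $D_x(a,c)\subset D_x(\{a,b,c\})=D_x(a,b)\cup D_x(b,c)$. With \eqref{eq:gq} this yields
\[
 g_x(a,c)\le16\,\prob(D_x(a,c))\le128\max\{g_x(a,b),\,g_x(b,c)\}.
\]
Since $(y|z)_x=-\log g_x(y,z)+\frac12\log p_x$ for all $y,z$, the claim follows by taking logarithms.
\qed

\medskip
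\pf{Corollary \ref{cor:iic}}
By inclusion--exclusion and compactness, it suffices to show that, for every finite set $A$ containing $o$, the numbers
\[
 h_k:=\prob(A\subset\cl(o)\,|\,o\lra x_k)=\frac{\tau(A\cup\{x_k\})}{\tau(o,x_k)}\in(0,1]
\]
converge. For large $k\ne l$ the set $B=\{x_k,x_l\}$ is disjoint from $A$. By \eqref{eq:three},
\[
 \theta=\frac{\tau(A\cup B)}{\tau(A)\tau(B)}\le\frac{\tau(o,x_k,x_l)}{\tau(A)\,\tau(x_k,x_l)}\le\frac{8\,g_o(x_k,x_l)}{\tau(A)},
\]
and the right hand side tends to zero as $k,l\to\infty$. Apply Theorem \ref{thm:exact} with $A'=\{o\}$, once with $B'=\{x_k\}$ and once with $B'=\{x_l\}$.
This gives $(1-4\theta)^4\le h_k/h_l\le(1-4\theta)^{-4}$, so $(h_k)$ is a Cauchy sequence.
If $(y_k)$ converges to the same boundary point, then $(x_k|y_k)_o\to\infty$.
The same estimate with $B=\{x_k,y_k\}$, whenever $x_k\ne y_k$, shows that the two limits agree.
\qed

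\medskip
\pf{Corollary \ref{cor:univ}}
The explorations below stay in the finite sets $\Lambda_i$. So Lemma \ref{lem:bdry}, Proposition \ref{prop:ratio} and Lemma \ref{lem:pinch}
apply, with the same proofs, also when $G$ is infinite.

Fix $i$. Successively reveal every vertex of $\Lambda_i$ that is adjacent to $V\setminus\Lambda_i$ or to a revealed closed vertex.
Declare success if no vertex of $S_i$ is revealed. By assumption this has probability at least $1-\varepsilon$.
On success let $U$ be the component of the unrevealed part of $\Lambda_i$ that contains $S_i$.
The revealed vertices together with $V\setminus\Lambda_i$ form a connected set, so $U$ is a region.
Its boundary is revealed and open, and it is connected by Lemma \ref{lem:bdry}.

We pass from $R$ to $\hat R$ in three steps, replacing the point $x_i$ by the set $S_i$ at step $i$.
Consider one of the connection events involving $x_i$, before and after this replacement. Its other points or sets lie outside $\Lambda_i$.
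When $\partial U$ is open, both events require the same thing outside $U$, namely that these other points or sets are joined to $\partial U$.
Inside $U$, the first requires that $x_i$ is joined to $\partial U$, and the second that $S_i$, declared open, is joined to $\partial U$.
By Lemma \ref{lem:pinch}, the replacement multiplies the probability by a factor in $[\lambda_i,\lambda_i(1-\varepsilon)^{-2}]$,
where $\lambda_i$ does not depend on the other points or sets.
The index $i$ occurs twice in the numerator of the ratio and twice in its denominator.
So each of the three steps changes the ratio by a factor between $(1-\varepsilon)^4$ and $(1-\varepsilon)^{-4}$.
\qed


\begin{thebibliography}{99}
\bibitem{ADA99} M. Aizenman, B. Duplantier, A. Aharony, Path-crossing exponents and the external perimeter in 2D percolation, Phys. Rev. Lett. 83 (1999).
\bibitem{ACSW} M. Ang, G. Cai, X. Sun, B. Wu, Integrability of conformal loop ensemble: imaginary DOZZ formula and beyond, arXiv:2107.01788.
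\bibitem{BI12} D. Beliaev, K. Izyurov, A proof of factorization formula for critical percolation, Comm. Math. Phys. 310 (2012).
\bibitem{B18} I. Benjamini, Percolation and coarse conformal uniformization, Contemp. Math. 719 (2018).
\bibitem{Cai26} G. Cai, Boundary four-point connectivities of conformal loop ensembles, arXiv:2603.28161.
\bibitem{Cam24} F. Camia, Conformal covariance of connection probabilities and fields in 2D critical percolation, Comm. Pure Appl. Math. 77 (2024).
\bibitem{Boot26} Conformal bootstrap for Conformal Loop Ensembles, preprint, arXiv:2612.41188.
\bibitem{C15} R.P. Conijn, Factorization formulas for 2D critical percolation, revisited, Stochastic Process. Appl. 125 (2015); arXiv:1502.04387.
\bibitem{DV11} G. Delfino, J. Viti, On three-point connectivity in two-dimensional percolation, J. Phys. A 44 (2011).
\bibitem{GPS13} C. Garban, G. Pete, O. Schramm, Pivotal, cluster, and interface measures for critical planar percolation, J. Amer. Math. Soc. 26 (2013).
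\bibitem{Gl24} N. Gladkov, Percolation inequalities and decision trees, preprint (2024).
\bibitem{G99} G. Grimmett, Percolation, 2nd edition, Springer, 1999.
\bibitem{Ha60} T.E. Harris, A lower bound for the critical probability in a certain percolation process, Proc. Cambridge Philos. Soc. 56 (1960).
\bibitem{H25} T. Hutchcroft, Critical long-range percolation II: low effective dimension, preprint (2025).
\bibitem{K86} H. Kesten, The incipient infinite cluster in two-dimensional percolation, Probab. Theory Related Fields 73 (1986).
\bibitem{KT23} L. K\"ohler-Schindler, V. Tassion, Crossing probabilities for planar percolation, Duke Math. J. 172 (2023).
\bibitem{Vor26} OpenAI, Cardy's formula for critical Poisson--Voronoi percolation, preprint (2026), github.com/openai/math.
\bibitem{SKZ07} J.J.H. Simmons, P. Kleban, R.M. Ziff, Exact factorization of correlation functions in two-dimensional critical percolation, Phys. Rev. E 76 (2007).
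\bibitem{S01} S. Smirnov, Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits, C. R. Acad. Sci. Paris S\'er. I Math. 333 (2001).
\bibitem{T13} \'A. Tim\'ar, Boundary-connectivity via graph theory, Proc. Amer. Math. Soc. 141 (2013).
\end{thebibliography}

\end{document}
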